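\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\OP}{\mathrm{OP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}

\title{Cutoff and Limit Profile for high-temperature spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Glauber dynamics has cutoff with a bounded window for every Hamiltonian on the hypercube whose Hessian is small in operator norm. This covers all mixed $p$-spin glasses at sufficiently high temperature, in any external field. For the zero-field models with even $p\ge4$ we also find the limit profile, which is Gaussian from every starting point. The proof of the profile resembles in outline the method used by Karageorgiou and Prodromidis for the Curie-Weiss model: the vector of magnetizations determines the law of the chain up to a small error, and the last part of the evolution is a Gaussian shift.
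\end{abstract}

\section{Introduction}

A sequence of Markov chains has a \textit{cutoff} when its distance to equilibrium falls from almost 1 to almost 0 during a period much shorter than the mixing time. Glauber dynamics is expected to behave in this way whenever the temperature is high. For the ferromagnetic Ising model this was proven by Levin, Luczak and Peres on the complete graph \cite{LLP}, and by Lubetzky and Sly on lattices \cite{LS1} and, at sufficiently high temperature, on all bounded degree graphs \cite{LS2}. Yang and Sly \cite{YS} recently obtained a bounded window for the Potts model on the torus.

The shape of the fall, called the \textit{limit profile}, is known in fewer cases. The classical example is the random walk on the hypercube \cite{DGM}. Building on work of Olesker-Taylor and Schmid \cite{OTS}, Karageorgiou and Prodromidis \cite{KP} found the profile of the Curie-Weiss model; see also \cite{GP}. In their argument, symmetry reduces the chain to two magnetizations. These move almost deterministically at first and are approximately Gaussian afterwards. A short final stretch of time then turns this weak approximation into one in total variation.

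Here we consider mean-field spin glasses. The total interaction at a site now diverges with the size of the system, and there is neither monotonicity nor a symmetry of the given sample. Functional inequalities and fast mixing at high temperature were established in \cite{BB,EKZ} for the Sherrington-Kirkpatrick (SK) model and in \cite{ABXY,AJKPV} for mixed $p$-spin models. The closest result to ours is the preprint \cite{OAI}, which proves worst-case cutoff for the zero-field SK model in its whole high-temperature phase and identifies the mixing time to leading order. To our knowledge, cutoff was open for $p\ge3$, and neither a bounded window nor a limit profile was known for any of these models.

We prove cutoff with a bounded window under a smallness condition on the Hessian, of the kind used in \cite{AJKPV} for fast mixing. For even $p\ge4$ we then find the profile, by an argument similar in outline to that of \cite{KP}. In place of the exact reduction to two coordinates, we show that the $n$ magnetizations are the only slow observables, even far from equilibrium. This lets us replace the starting point by an equilibrium measure in a weak external field, chosen to produce the same magnetizations. The evolution of this tilted measure is asymptotically a Gaussian shift, and one last unit of time gives the comparison in total variation.

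Our results need the temperature to be sufficiently high, so for the SK model they cover a smaller range than \cite{OAI}. We do not determine the profile for $p=2$ or for odd $p$.

\subsection{Definitions and main results}

Let $\Omega=\{-1,1\}^n$. We write $T_k$ for the map of $\R^n$ that changes the sign of coordinate $k$, and $\sigma^k=T_k\sigma$. For $g:\Omega\to\R$, set
$$\partial_kg(\sigma)=\frac{\sigma_k\,(g(\sigma)-g(\sigma^k))}{2},\qquad \nabla g=(\partial_kg)_{k\le n},\qquad \Lip(g)=\max_\Omega|\nabla g|,$$
where $|\cdot|$ is the Euclidean norm. The function $\partial_kg$ does not depend on $\sigma_k$. For a probability measure $\nu$, we write $\nu(g)$ for the mean of $g$, and $\|v\|_\nu=\nu(|v|^2)^{1/2}$ for vector-valued $v$. We call $\nu(\sigma)\in\R^n$ the \textit{magnetization} of $\nu$.

\begin{defn}[Glauber dynamics]
\begin{itemize}
\item The Gibbs measure of $H:\Omega\to\R$ is $\pi\propto e^H$. We set $m_i=\tanh(\partial_iH)$.
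\item In the Glauber dynamics, each spin is resampled at rate 1 from its conditional law under $\pi$. Spin $i$ therefore flips at rate $c_i=(1-\sigma_im_i)/2$, and the generator is
$$Lg=\sum_ic_i\,(g(\sigma^i)-g(\sigma))=(m-\sigma)\cdot\nabla g.$$
\item The semigroup $P_t=e^{tL}$ is reversible for $\pi$. Its spectral gap is denoted by $\gamma$.
\end{itemize}
\end{defn}

\begin{defn}[Cutoff and Limit Profile]
\begin{itemize}
\item Let $\dd_x(t)=\|\delta_xP_t-\pi\|_\TV$ and $t_x(\varepsilon)=\inf\{t\ge0:\dd_x(t)\le\varepsilon\}$. Their maxima over $x\in\Omega$ are $\dd_n(t)$ and $\tmix(\varepsilon)$.
\item A sequence of chains has cutoff with a bounded window if, for each $\varepsilon\in(0,1/2)$, we have $\tmix(\varepsilon)\to\infty$ and $\tmix(\varepsilon)-\tmix(1-\varepsilon)=O(1)$.
\item It has limit profile $\Psi$, with center $t_n$ and scale $w_n$, if $\dd_n(t_n+\theta w_n)\to\Psi(\theta)$ for all $\theta\in\R$.
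\end{itemize}
\end{defn}

\begin{defn}[Mixed $p$-spin model]
Fix $\beta_2,\beta_3,\ldots\ge0$, finitely many of them nonzero, and put $\beta^2=\sum_pp^4\beta_p^2$. Let $J=(J_S)_{S\subseteq[n]}$ be independent standard Gaussians and $\sigma_S=\prod_{i\in S}\sigma_i$. The model with external field $h\in\R^n$ has Hamiltonian $H_J(\sigma)+h\cdot\sigma$, where
$$H_J(\sigma)=\sum_p\frac{\beta_p\sqrt{p!}}{n^{(p-1)/2}}\sum_{|S|=p}J_S\sigma_S.$$
The SK model is the case in which only $\beta_2$ is nonzero.
\end{defn}

Our first theorem is deterministic. Its only hypothesis concerns the matrix $\nabla^2H=(\partial_i\partial_kH)_{i,k}$:
\begin{equation}\label{hess}
\max_{\sigma\in\Omega}\|\nabla^2H(\sigma)\|_\OP\le b.
\end{equation}

\begin{thm}\label{thm-window}
There are absolute constants $b_0,C>0$ with the following property. If $H$ satisfies (\ref{hess}) with $b\le b_0$, then for every $x\in\Omega$ and $\varepsilon\in(0,1/2)$,
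$$t_x(\varepsilon)-t_x(1-\varepsilon)\le75\log(1/\varepsilon),$$
and
$$\left(\tfrac12-Cb\right)\log n-C\log\tfrac1\varepsilon\le\tmix(1-\varepsilon)\le\tmix(\varepsilon)\le(1+Cb)\log n+C\log\tfrac1\varepsilon.$$
Hence every sequence of such chains with $n\to\infty$ has cutoff with a bounded window. If $\beta\le b_0/6$, the mixed $p$-spin model satisfies the hypothesis for all $h\in\R^n$, with probability tending to 1.
\end{thm}

Let $\Phi$ be the standard normal distribution function and $\varepsilon_0=2\Phi(1/2)-1$.

\begin{thm}\label{thm-profile}
Consider the mixed $p$-spin model with $h=0$ and $\beta\le b_0/6$, and suppose that $\beta_p=0$ unless $p$ is even and $p\ge4$. Then, for every $\theta\in\R$, in probability over the disorder,
$$\dd_n\left(\tmix(\varepsilon_0)+\frac\theta\gamma\right)\xrightarrow[n\to\infty]{}\Psi(\theta):=\left\|N(e^{-\theta},1)-N(0,1)\right\|_\TV=2\Phi\left(\frac{e^{-\theta}}2\right)-1.$$
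Moreover, $\max_{x\in\Omega}|\dd_x(t_x(\varepsilon_0)+\theta/\gamma)-\Psi(\theta)|\to0$ in probability.
\end{thm}

The center and the scale depend on the sample. We will see that $0.99\le\gamma\le1$ with probability tending to 1.

Throughout, $C$ denotes an absolute constant that may change from line to line. The constant $b_0$ is chosen last, small enough for the finitely many requirements below.

\subsection{Reduction to a Poincar\'e inequality}

Define $\Gamma(g)=\sum_ic_i(\partial_ig)^2$, so that $L(g^2)-2gLg=4\Gamma(g)$ and $\Gamma(g)\le|\nabla g|^2$. The principle that a variance bound for the law at time $t$ controls the window comes from Salez \cite{Sal} and Pedrotti and Salez \cite{PS1,PS2}. We use it in the following form.

\begin{lem}\label{reduction}
Suppose that $\Var_\nu(g)\le K\nu(\Gamma(g))$ for all $g$, both for $\nu=\pi$ and for $\nu=\delta_xP_t$, $t\ge0$. Then $t_x(\varepsilon)-t_x(1-\varepsilon)\le\frac{3K}4\log(1/\varepsilon)$ for $\varepsilon\in(0,1/2)$.
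\end{lem}
\begin{proof}
Write $\mu=\delta_xP_t=f\pi$, and set
$$\psi=\frac{f-1}{f+1},\qquad\Delta(t)=\frac12\pi\left(\frac{(f-1)^2}{f+1}\right)=2\pi\left(\frac1{1+f}\right)-1.$$
By Cauchy-Schwarz and $|\psi|\le1$, we have $\dd_x^2\le\Delta\le\dd_x<1$. Also $\mu(\psi)=\Delta=-\pi(\psi)$ and $(\mu+\pi)(\psi^2)=2\Delta$, so
$$\Var_\mu(\psi)+\Var_\pi(\psi)=2\Delta(1-\Delta).$$
By reversibility $\partial_tf=Lf$. Summing over the edges $\{\sigma,\sigma^k\}$ of the cube, with $f=f(\sigma)$ and $\tilde f=f(\sigma^k)$,
$$-\Delta'=2\sum_{\{\sigma,\sigma^k\}}\pi(\sigma)c_k(\sigma)\frac{(f-\tilde f)^2(2+f+\tilde f)}{(1+f)^2(1+\tilde f)^2}=2(\mu+\pi)(\Gamma(\psi))\ge\frac4K\Delta(1-\Delta).$$
Thus $e^{4t/K}\Delta/(1-\Delta)$ is non-increasing. The ratio $\Delta/(1-\Delta)$ is at most $1/\varepsilon$ at time $t_x(1-\varepsilon)$. After a further time $\frac{3K}{4}\log(1/\varepsilon)$ it is at most $\varepsilon^2$, and then $\dd_x\le\varepsilon$.
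\end{proof}

\section{Analysis of the magnetization}

We will need to change the Hamiltonian during the evolution. A \textit{schedule} is a piecewise constant family $(H_t)_{t\ge0}$ of Hamiltonians satisfying (\ref{hess}). Its transition operators are $P_{s,t}$, and $L,m,c_i,\Gamma$ refer to the Hamiltonian in force at the time considered. A measure is \textit{reachable} if it equals $\delta_xP_{0,t}$ for some $x$, $t$ and schedule, or is a limit of such measures. Gibbs measures of Hamiltonians satisfying (\ref{hess}) are reachable, and running a schedule preserves reachability.

We record three standard facts. Let $\nu_s=\nu_0P_{0,s}$, and let $\nu_s',m'$ correspond to a second schedule with the same initial law. Differentiating $\nu_s((P_{s,t}g)^2)$ and $\nu_s'(P_{s,t}g)$ in $s$ gives
\begin{align}
\nu_t(g^2)-\nu_0((P_{0,t}g)^2)&=4\int_0^t\nu_s(\Gamma(P_{s,t}g))\,\dd s,\label{var-id}\\
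\nu_t'(g)-\nu_t(g)&=\int_0^t\nu_s'\big((m'-m)\cdot\nabla P_{s,t}g\big)\,\dd s.\label{perturb}
\end{align}
On $[-1,1]^n$, the gradient of the multilinear extension of $g$ is an average of values of $\nabla g$. Therefore
\begin{equation}\label{osc}
|g(x)-g(x')|\le|x-x'|\Lip(g).
\end{equation}

\subsection{Gradient and variance bounds}

We use semigroup interpolation in the style of Bakry and \'Emery \cite{BGL}. The difficulty is that the rates $c_i$ have no uniform lower bound.

\begin{lem}\label{compare}
Let $P'$ and $P''$ be spin-flip evolutions whose rates satisfy $\sum_i(c_i'-c_i'')^2/c_i''\le\kappa$ at all times and states. Then $(P'_{s,t}g)^2\le e^{\kappa(t-s)}P''_{s,t}(g^2)$.
\end{lem}
\begin{proof}
Put $g_r=P'_{r,t}g$ and $\Delta_i=g_r(\sigma^i)-g_r(\sigma)$. Completing the square,
$$\frac{\dd}{\dd r}P''_{s,r}(g_r^2)=P''_{s,r}\sum_i\left(c_i''\Delta_i^2+2(c_i''-c_i')g_r\Delta_i\right)\ge-\kappa P''_{s,r}(g_r^2).\qedhere$$
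\end{proof}

Write $H_{ik}=\partial_i\partial_kH$. Flipping spin $k$ changes $\partial_iH$ by $2|H_{ik}|$, and both $\log c_i$ and $\log(1-m_i^2)$ are 2-Lipschitz functions of $\partial_iH$. Since $\sum_iH_{ik}^2\le b^2$, we get
\begin{equation}\label{kappa}
\sum_{i\ne k}\frac{(c_i(\sigma^k)-c_i(\sigma))^2}{c_i(\sigma)}\le\kappa:=Cb^2,
\end{equation}
and $\partial_km_i=(1-m_i^2)(H_{ik}+E_{ik})$ with $|E_{ik}|\le CH_{ik}^2$. The absolute row and column sums of $E$ are at most $Cb^2$, so the same bound holds for $\|E\|_\OP$. As $1-m_i^2\le4c_i$, the matrix $M$ defined by $(Mv)_k=\sum_i(\partial_km_i)v_i$ satisfies
\begin{equation}\label{M}
|Mv|^2\le Cb^2\sum_ic_iv_i^2.
\end{equation}
Note also that $\Lip(m_k)\le\Lip(\partial_kH)\le b$.

Let $L^{(k)}$ be the generator in which spin $k$ flips at rate $c_k(\sigma)$ and spin $i\ne k$ flips at rate $c_i(\sigma^k)$. The product rule $\partial_k(uv)=u(\sigma^k)\partial_kv+v\,\partial_ku$ yields
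\begin{equation}\label{commute}
\partial_kLg=(L^{(k)}-1)\partial_kg+(M\nabla g)_k.
\end{equation}

\begin{lem}\label{gradient}
For any $\nu_0$ and $g$, set $v_s=\nabla P_{s,t}g$, $N_s=\|v_s\|_{\nu_s}^2$ and $D_s=\sum_k\nu_s(\Gamma(v_{s,k}))$. Away from the jump times of the schedule,
\begin{equation}\label{odes}
N_s'\ge2N_s+4D_s-Cb(N_s+D_s),\qquad\left|\frac{\dd}{\dd s}\nu_s(v_s)-\nu_s(v_s)\right|\le Cb\sqrt{N_s+D_s}.
\end{equation}
Consequently, with $\rho=1-Cb\ge0.99$,
\begin{gather}
|\nabla P_{s,t}g|^2\le e^{-2\rho(t-s)}P_{s,t}|\nabla g|^2,\label{contract}\\
\left|\int_0^t\nu_s(v_s)\,\dd s-(1-e^{-t})\nu_t(\nabla g)\right|\le Cb\|\nabla g\|_{\nu_t}.\label{response}
\end{gather}
\end{lem}
\begin{proof}
By (\ref{commute}), $-\partial_sv=(L-1)v+R$, where $R_k=(Mv)_k+(L^{(k)}-L)v_k$. From (\ref{kappa}), (\ref{M}) and Cauchy-Schwarz we obtain $\|R\|_{\nu_s}^2\le Cb^2(N_s+D_s)$. Now (\ref{odes}) follows from
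$$N_s'=2N_s+4D_s-2\nu_s(v\cdot R),\qquad\frac{\dd}{\dd s}\nu_s(v)=\nu_s(v)-\nu_s(R).$$
In particular $N'\ge2\rho N+3D$. Starting from a point mass, this gives (\ref{contract}).

It also gives $(e^{t-s}N_s)'\ge\frac12e^{t-s}(N_s+D_s)$. Hence $\int_0^te^{t-s}(N_s+D_s)\,\dd s\le2N_t$, and $\int_0^t\|R\|_{\nu_s}\dd s\le Cb\sqrt{N_t}$ by Cauchy-Schwarz. Solving the equation for $\nu_s(v)$ shows that the vector on the left of (\ref{response}) is $\int_0^t(1-e^{-s})\nu_s(R)\,\dd s$, which finishes the proof.
\end{proof}

For a fixed Hamiltonian, (\ref{osc}) and (\ref{contract}) applied to indicator functions give
\begin{equation}\label{crude}
\dd_n(t)\le ne^{-\rho t}.
\end{equation}
Applied to an eigenfunction, (\ref{contract}) gives $\gamma\ge\rho$. The Dirichlet form is
\begin{equation}\label{dirichlet}
-\pi(gLg')=\sum_i\pi\big((1-m_i^2)\,\partial_ig\,\partial_ig'\big),
\end{equation}
and $\pi(1-m_1^2)\le\Var_\pi(\sigma_1)$, so $\gamma\le1$.

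\begin{prop}\label{poincare}
If $\nu$ is reachable and $\Gamma$ is formed from any Hamiltonian, then
$$\Var_\nu(g)\le100\,\nu(\Gamma(g))\le100\,\|\nabla g\|_\nu^2.$$
\end{prop}
\begin{proof}
It suffices to treat $\nu=\nu_t$ with $\nu_0=\delta_x$. Let $V=\Var_\nu(g)$, and let $P^{(k)}$ be the evolution generated by $L^{(k)}$. By (\ref{commute}),
$$v_{s,k}=e^{-(t-s)}P^{(k)}_{s,t}\partial_kg+\int_s^te^{-(r-s)}P^{(k)}_{s,r}(Mv_r)_k\,\dd r.$$
By Cauchy-Schwarz, Lemma \ref{compare}, (\ref{kappa}) and (\ref{M}), the squares of these integrals sum over $k$ to at most
$$Cb^2\int_s^te^{-(1-\kappa)(r-s)}P_{s,r}\Gamma(P_{r,t}g)\,\dd r.$$
Using (\ref{var-id}) twice, we find
\begin{equation}\label{V}
V\le8\sum_kI_k+Cb^2V,\qquad I_k=\int_0^te^{-2(t-s)}\nu_s\left(c_k\big(P^{(k)}_{s,t}\partial_kg\big)^2\right)\dd s.
\end{equation}

Let $\hat c_k$ be the rates appearing in the $\Gamma$ of the statement. Since $\hat c_k(\sigma)+\hat c_k(\sigma^k)=1$, we can write $\partial_kg=G_++G_-$, where $G_\pm$ do not depend on $\sigma_k$, have disjoint supports, and $\hat c_k\ge1/2$ on $\{\sigma_k=\alpha,\ G_\alpha\ne0\}$ for $\alpha=\pm1$. Setting $\Theta_\alpha=\nu_t(\mathbf1_{\sigma_k=\alpha}G_\alpha^2)$, we have
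$$\Theta_++\Theta_-\le2\nu_t(\hat c_k(\partial_kg)^2).$$

Let $F^\alpha$ be the evolution of the other $n-1$ spins when spin $k$ is frozen at $\alpha$. We extend it to $\Omega$ by letting spin $k$ flip at rate $c_k$ without affecting the others. Lemma \ref{compare} and (\ref{kappa}) then give
$$\big(P^{(k)}_{s,t}G_\alpha\big)^2\le e^{\kappa(t-s)}F^\alpha_{s,t}(G_\alpha^2).$$
Let $p_\alpha=(1+\alpha m_k)/2$ be the probability that an update sets spin $k$ to $\alpha$. Then $c_k\le\mathbf1_{\sigma_k=\alpha}+p_\alpha$, and
$$e^{-(t-s)}\nu_s\big(\mathbf1_{\sigma_k=\alpha}F^\alpha_{s,t}(G_\alpha^2)\big)\le\Theta_\alpha,\qquad\int_0^te^{-(t-s)}\nu_s\big(p_\alpha F^\alpha_{s,t}(G_\alpha^2)\big)\,\dd s\le\Theta_\alpha.$$
The first inequality restricts the expectation $\Theta_\alpha$ to the event that spin $k$ is not updated in $(s,t]$. The second decomposes it according to the time of the last update of spin $k$. Therefore
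$$I_k\le2\left(\frac1{1-\kappa}+1\right)(\Theta_++\Theta_-)\le12\,\nu_t(\hat c_k(\partial_kg)^2).$$
By (\ref{V}), $(1-Cb^2)V\le96\,\nu(\Gamma(g))$, as required.
\end{proof}

\subsection{First part of the process}

We now show that every observable is the sum of a linear function and a part that relaxes strictly faster. The proof uses a monotone quadratic form, a device from hyperbolic dynamics \cite{Lew}. For lattice models in equilibrium, a splitting of this kind goes back to Minlos \cite{Min}. Set $\delta=1/200$ and
$$Q_\nu(g)=\|\nabla g\|_\nu^2-2|\nu(\nabla g)|^2=\sum_k\Var_\nu(\partial_kg)-|\nu(\nabla g)|^2.$$

\begin{lem}\label{split}
Let $\nu$ be reachable and let $P=P_{0,t}$ come from a schedule.
\begin{enumerate}
\item For every $g$, $Q_\nu(Pg)\le e^{-2(1+\delta)t}Q_{\nu P}(g)$.
\item If $z\in\R^n$ and $G=P(z\cdot\sigma)$, then $|\nu(\nabla G)|\ge e^{-(1+\delta)t}|z|$ and $\|\nabla G\|_\nu\le\sqrt2\,|\nu(\nabla G)|$.
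\item For every $g$ there is $z\in\R^n$ with $|z|\le\sqrt2\,\|\nabla g\|_{\nu P}$ such that $G=P(g-z\cdot\sigma)$ satisfies
$$\nu(\nabla G)=0\qquad\text{and}\qquad\|\nabla G\|_\nu\le e^{-(1+\delta)t}\|\nabla g\|_{\nu P}.$$
\end{enumerate}
\end{lem}
\begin{proof}
In the notation of Lemma \ref{gradient}, let $Q_s=N_s-2|\nu_s(v_s)|^2$. Proposition \ref{poincare}, applied to each coordinate of $v_s$, gives $100D_s\ge(N_s+Q_s)/2$. By (\ref{odes}),
$$Q'\ge2Q+2D-CbN\ge2Q+\frac{N+Q}{100}-CbN\ge2(1+\delta)Q.$$
This proves the first claim. The second follows because $Q_{\nu P}(z\cdot\sigma)=-|z|^2$.

By the second claim, the linear map $z\mapsto\nu(\nabla P(z\cdot\sigma))$ is invertible, so we can choose $z$ with $\nu(\nabla G)=0$. The first claim now reads
$$0\le e^{2(1+\delta)t}\|\nabla G\|_\nu^2\le\sum_k\Var_{\nu P}(\partial_kg)-|\nu P(\nabla g)-z|^2,$$
which bounds both $\|\nabla G\|_\nu$ and $|z|$ as stated.
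\end{proof}

For a fixed Hamiltonian and starting point $x$, write $\mu_t=\delta_xP_t$ and
$$y(t)=\frac{\dd}{\dd t}\mu_t(\sigma)=\mu_t(m-\sigma).$$
The next proposition is our counterpart of the first stage of \cite{KP}.

\begin{prop}\label{velocity}
For all $t\ge0$ and all $g$,
\begin{equation}\label{slave}
|\mu_t(Lg)|\le\sqrt2\,|y(t)|\,\|\nabla g\|_{\mu_t}\qquad\text{and}\qquad|y'(t)+y(t)|\le Cb|y(t)|.
\end{equation}
If $\dd_x(t)\le1-\varepsilon$, then $|y(t-s)|\le C\varepsilon^{-1/2}e^{(1+Cb)s}$ for $0\le s\le t$.
\end{prop}
\begin{proof}
Apply the third part of Lemma \ref{split} with $\nu=\delta_x$. Since $\nabla G(x)=0$, we have $LG(x)=0$, that is, $\mu_t(Lg)=z\cdot y(t)$. This proves the first inequality. For the second, take $g=e\cdot m$ with $|e|=1$. Then $\mu_t(Lg)=e\cdot(y'+y)$, and $|\nabla g|=|Me|\le Cb$.

It follows that $|y|$ decays at an exponential rate between $1-Cb$ and $1+Cb$. Integrating $y'+y$ over $[t,\infty)$ gives $|y(t)+\mu_t(\sigma)-\pi(\sigma)|\le Cb|y(t)|$, so $|y(t)|\le2|\mu_t(\sigma)-\pi(\sigma)|$.

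If $\dd_x(t)\le1-\varepsilon$, the measure $\mu_t\wedge\pi$ has mass at least $\varepsilon$. Integrating $(\mu_t(g)-\pi(g))^2\le2(g-\mu_t(g))^2+2(g-\pi(g))^2$ against it yields
$$\varepsilon(\mu_t(g)-\pi(g))^2\le2\Var_{\mu_t}(g)+2\Var_\pi(g).$$
Taking $g=e\cdot\sigma$ and using Proposition \ref{poincare}, we get $|y(t)|\le C\varepsilon^{-1/2}$. The last claim follows from the bound on the decay rate.
\end{proof}

\subsection{Two auxiliary lemmas}

The first lemma is the usual consequence of a Poincar\'e inequality, see \cite{AS}.

\begin{lem}\label{expmom}
There is an absolute constant $c_0>0$ with the following property. If $\nu$ is reachable, or is a product of two reachable measures, and $\ell=\Lip(g)\le c_0$, then $\nu(e^{g-\nu(g)})\le e^{C\ell^2}$. In particular, $\nu((g-\nu(g))^6)\le C\Lip(g)^6$ for every $g$.
\end{lem}
\begin{proof}
By Proposition \ref{poincare} and tensorization of the variance,
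$$\Var_\nu(e^{g/2})\le100\|\nabla e^{g/2}\|_\nu^2\le C\ell^2\nu(e^g).$$
Hence $\nu(e^g)\le(1-C\ell^2)^{-1}\nu(e^{g/2})^2$. Iterating gives $\nu(e^g)\le e^{\nu(g)}\prod_{j\ge0}(1-C\ell^24^{-j})^{-2^j}$, which is the first claim. The second follows by scaling.
\end{proof}

\begin{lem}\label{pspin}
\begin{enumerate}
\item With probability tending to 1, $H_J$ satisfies (\ref{hess}) with $b=6\beta$.
\item Suppose that $\beta_2=\beta_3=0$. If $\nu$ is reachable and $|\nu(\sigma)|\le n^{1/4}$, then for every vector $J'$ of couplings,
$$\|\nabla H_{J'}\|_\nu\le C'n^{-3/4}|J'|,$$
where $C'$ depends only on $(\beta_p)$.
\end{enumerate}
\end{lem}
\begin{proof}
For fixed $\sigma$ and a unit vector $z$, the variable $z\cdot\nabla^2H_J(\sigma)z$ is a centered Gaussian. Its variance is at most
$$\sum_p\frac{\beta_p^2\,p!}{n^{p-1}}\,p(p-1)\sum_{|S|=p}\ \sum_{i\ne j\in S}z_i^2z_j^2\le\frac{\beta^2}n.$$
The operator norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on a $1/4$-net of the sphere, and there is such a net with at most $9^n$ points. So the first claim fails with probability at most $2\cdot18^ne^{-9n/2}\to0$.

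For the second, let $\Sigma_p$ be the matrix $(\nu(\sigma_S\sigma_{S'}))$ indexed by sets of size $p-1$. Expanding $\partial_iH_{J'}$ gives
$$\|\nabla H_{J'}\|_\nu^2\le C'|J'|^2\max_{p:\,\beta_p>0}n^{-(p-1)}\|\Sigma_p\|_\OP.$$
Let $\sigma,\sigma'$ be independent samples from $\nu$. Bounding the operator norm by the Frobenius norm and using $p\ge4$,
$$\|\Sigma_p\|_\OP^2\le\E(\sigma\cdot\sigma')^{2(p-1)}\le n^{2(p-1)-6}\,\E(\sigma\cdot\sigma')^6.$$
The function $\sigma\cdot\sigma'$ has mean $|\nu(\sigma)|^2\le\sqrt n$ and gradient of norm $\sqrt{2n}$. By Lemma \ref{expmom}, its sixth moment is at most $Cn^3$.
\end{proof}

\section{Gaussian Approximation and TV distances}

In this section, $H=H_J$ is as in Theorem \ref{thm-profile}, $b=b_0$, and $n$ is large. Since $H$ is even, $\pi(\sigma)=\pi(m)=0$. We write $\pi_w$, $P^w_t$ and $m^w$ for the objects associated with $H+w\cdot\sigma$, which has the same Hessian as $H$. Let
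$$q_k(u)=\pi(\sigma_kP_u\sigma_k).$$
For $\xi\in\Omega$, the coordinatewise product of $\xi$ and $w$ is denoted by $\xi w$.

\subsection{Approximate symmetries}

The law of the disorder is invariant under permutations and sign changes of the spins. For $p\ge4$, concentration is strong enough that a single sample inherits these symmetries, simultaneously for all starting points and all weak fields.

\begin{prop}\label{symm}
With probability tending to 1, $H$ satisfies (\ref{hess}) and the following hold for all $x,\xi\in\Omega$, $k\le n$, $|z|=1$, $|w|\le n^{0.02}$, $t\in[0.44\log n,2\log n]$ and $r,u\in[0,2\log n]$.
\begin{enumerate}
\item The measures $\nu^w=\delta_xP_tP_r^wP_u$ satisfy
$$|\nu^{T_kw}(\sigma)-T_k\nu^w(\sigma)|\le n^{-1/9}\qquad\text{and}\qquad|\nu^w(m_k)|\le n^{-1/9}+|w_k|.$$
\item $\big|\,\|\pi_{\xi w}P_u-\pi\|_\TV-\|\pi_wP_u-\pi\|_\TV\big|\le n^{-1/9}$.
\item $\big|\pi\big((z\cdot\sigma)P_u(z\cdot\sigma)\big)-q_k(u)\big|\le n^{-1/9}$.
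\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal K$ be the convex set of $J$ for which (\ref{hess}) holds. By Lemma \ref{pspin}, $\PR(\mathcal K)\to1$. For a signed permutation matrix $O$, define $J^O$ by $H_{J^O}(\sigma)=H_J(O\sigma)$. The map $J\mapsto J^O$ is orthogonal and preserves $\mathcal K$. If $X$ is the dynamics for $J^O$ with field $w$ started at $x$, then $OX$ is the dynamics for $J$ with field $Ow$ started at $Ox$.

Suppose that $F$ is $n^{-0.7}$-Lipschitz on $\mathcal K$, and extend it to all $J$ with the same constant. Since $F(J)-F(J^O)$ has mean zero, Gaussian concentration gives
\begin{equation}\label{conc}
\PR\left(J\in\mathcal K,\ |F(J)-F(J^O)|>n^{-1/8}\right)\le2\exp(-n^{1.15}/8).
\end{equation}
When $O=T_k$, it is enough that $F$ be Lipschitz in the variables $(J_S)_{S\ni k}$, because we can condition on the others.

On $\mathcal K$, the functions $F$ used below are $Cn$-Lipschitz in the parameters $t,r,u,w,z$, by (\ref{perturb}), (\ref{contract}) and the fact that the total jump rate is at most $n$. There are $e^{O(n\log n)}$ choices of $x$, $k$, $O$ and a point in an $n^{-2}$-net of the parameters. So (\ref{conc}) gives $|F(J)-F(J^O)|\le2n^{-1/8}$ for all parameters at once, with probability tending to 1. It remains to choose $F$ and to bound its derivative along a unit vector $J'$ at points of $\mathcal K$. The corresponding derivative of $m_i^w$ is $\dot m_i=(1-(m_i^w)^2)\partial_iH_{J'}$.

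\medskip\noindent\textbf{First claim:} Let $H^\circ(\sigma)=(H(\sigma)+H(\sigma^k))/2$. This Hamiltonian is even, satisfies (\ref{hess}), and does not involve $(J_S)_{S\ni k}$. Define $\tilde\nu^{x,w}$ in the same way as $\nu^w$, but with $H^\circ$ in place of $H$ until time $t_*=0.3\log n$. The two vectors $m$ differ by at most $\sqrt{1+b^2}$ in norm. By (\ref{perturb}), (\ref{osc}) and (\ref{contract}), if $\Lip(g)\le1$ and $x'\in\{x,x^k\}$, then
\begin{equation}\label{cavity}
|\tilde\nu^{x',w}(g)-\nu^w(g)|\le Ce^{-\rho(t-t_*)}\le n^{-1/8}.
\end{equation}

At all times after $t_*$, the modified process has magnetization of norm at most $\sqrt ne^{-\rho t_*}+C|w|\le n^{1/4}$. Indeed, without the field the magnetizations from $x$ and $-x$ are opposite, so (\ref{osc}) and (\ref{contract}) give the first term. The second comes from (\ref{perturb}).

Take $F=\tilde\nu^{x,w}(g)$ with $g=z\cdot\sigma$ or $g=m_k$, and let $J'$ be supported on sets containing $k$. Only times after $t_*$ contribute to the derivative of $F$. By (\ref{perturb}), (\ref{contract}) and Lemma \ref{pspin}, it is $O(n^{-3/4})$. For $g=m_k$ there is an additional term $\tilde\nu^{x,w}(\dot m_k)$, of the same order. In the two cases, respectively,
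$$F(J^{T_k})=\tilde\nu^{x^k,T_kw}(T_kz\cdot\sigma)\qquad\text{and}\qquad F(J^{T_k})=-\tilde\nu^{x^k,T_kw}(m_k).$$
Together with (\ref{cavity}), this proves the first inequality and shows that $|\nu^w(m_k)+\nu^{T_kw}(m_k)|\le4n^{-1/8}$. The second inequality follows, since $|\nu^w(m_k)-\nu^{T_kw}(m_k)|\le2b|w_k|/\rho$ by (\ref{perturb}).

\medskip\noindent\textbf{Second claim:} For $|g|\le1$, the derivative of $\pi_w(P_ug)$ is
$$\operatorname{Cov}_{\pi_w}(P_ug,H_{J'})+\int_0^u\pi_wP_{u'}\big(\dot m\cdot\nabla P_{u-u'}g\big)\,\dd u'.$$
All the measures here have magnetization of norm at most $C|w|$, so Lemma \ref{pspin} applies. The covariance is $O(n^{-3/4})$ by Proposition \ref{poincare}. The function inside the integral is bounded by $2|\nabla H_{J'}|\,\Gamma(P_{u-u'}g)^{1/2}$, so the integral is $O(n^{-3/4}\sqrt u)$ by Cauchy-Schwarz and (\ref{var-id}). Thus $F=\|\pi_wP_u-\pi P_u\|_\TV$ is $n^{-0.7}$-Lipschitz on $\mathcal K$, and we take $O=\operatorname{diag}(\xi)$.

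\medskip\noindent\textbf{Third claim:} Let $g=z\cdot\sigma$ and $F=\pi(gP_ug)$. By reversibility, the derivative of $F$ is
$$\operatorname{Cov}_\pi(gP_ug,H_{J'})+\int_0^u\pi\big((P_{u'}g)\ \dot m\cdot\nabla P_{u-u'}g\big)\,\dd u'.$$
This is $O(n^{-3/4})$, because $\pi(g^4)\le C$ and $|\nabla P_{u-u'}g|\le e^{-\rho(u-u')}$. Averaging over all $O$ shows that $F$ is within $2n^{-1/8}$ of $n^{-1}\sum_jq_j(u)$. We apply this to $z$ and to the $k$-th coordinate vector.
\end{proof}

We call a sample $J$ \textit{good} if the conclusions of Proposition \ref{symm} hold for it. From now on, set
$$s=0.01\log n,\qquad\mathcal W=\{w\in\R^n:\ |w|\le n^{0.02},\ |w|_\infty\le n^{-0.03}\}.$$

\begin{lem}\label{rate}
Fix $T>0$. Uniformly over good samples, $k\le n$ and $\theta\in[0,T]$,
$$q_k(2s+2+2\theta)=(1+o(1))\,e^{-2\gamma\theta}q_k(2s+2).$$
\end{lem}
\begin{proof}
Let $L\varphi=-\gamma\varphi$ with $\pi(\varphi^2)=1$. Since $\gamma<1+\delta$, the first part of Lemma \ref{split} forces $Q_\pi(\varphi)\le0$. By (\ref{dirichlet}),
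$$\gamma\,\pi(\sigma_k\varphi)=\pi((1-m_k^2)\partial_k\varphi)\qquad\text{and}\qquad\|\nabla\varphi\|_\pi^2\ge\gamma.$$
Also $\pi(m_k^4)\le\Var_\pi(m_k)\le Cb^2$. Therefore
$$\gamma|\pi(\sigma\varphi)|\ge|\pi(\nabla\varphi)|-Cb\|\nabla\varphi\|_\pi\ge(2^{-1/2}-Cb)\sqrt\gamma,$$
and $|\pi(\sigma\varphi)|\ge1/2$.

Put $u_0=2s+2$. Take $z$ parallel to $\pi(\sigma\varphi)$ in the third part of Proposition \ref{symm}, and expand $z\cdot\sigma$ in eigenfunctions. This gives
$$q_k(u_0)\ge\tfrac14e^{-\gamma u_0}-n^{-1/9}\ge\tfrac15e^{-\gamma u_0}.$$
By the spectral theorem, $u\mapsto\log(e^{\gamma u}q_k(u))$ is convex and non-increasing, and it vanishes at 0. So its slope on $[u_0,\infty)$ lies between $-(\log5)/u_0$ and 0.
\end{proof}

\subsection{TV distance of tilted measures}

By Proposition \ref{symm}, we may give the field independent random signs. The Gaussian approximation then reduces to the central limit theorem for these signs.

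\begin{lem}\label{signs}
Let $\nu$ be reachable, $a=\nu(\sigma)$ and $w\in\mathcal W$. If $\xi$ is uniform on $\Omega$, then
$$Z_\nu:=\nu\left(e^{\xi w\cdot(\sigma-a)}\right)\exp\left(-\frac12\sum_kw_k^2(1-a_k^2)\right)$$
satisfies $\E_\xi(Z_\nu-1)^2\le Cn^{-0.02}$.
\end{lem}
\begin{proof}
Let $\zeta^2=\sum_kw_k^4\le n^{-0.02}$ and
$$U(\sigma)=\frac12\sum_kw_k^2\left((\sigma_k-a_k)^2-1+a_k^2\right)=-\sum_kw_k^2a_k(\sigma_k-a_k).$$
Averaging over $\xi$ produces a product of hyperbolic cosines, and $x^2/2-x^4\le\log\cosh x\le x^2/2$. By Jensen's inequality, $\E_\xi Z_\nu\ge e^{-C\zeta^2}\nu(e^U)\ge e^{-C\zeta^2}$. Moreover,
$$\E_\xi Z_\nu^2\le(\nu\otimes\nu)\left(\exp\Big(U(\sigma)+U(\sigma')+\sum_kw_k^2(\sigma_k-a_k)(\sigma_k'-a_k)\Big)\right).$$
The exponent has mean zero and gradient of norm at most $C\zeta$. So $\E_\xi Z_\nu^2\le e^{C\zeta^2}$ by Lemma \ref{expmom}.
\end{proof}

\begin{prop}\label{gauss}
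Fix $T>0$ and let $S(w)=(\sum_kw_k^2q_k(2s+2))^{1/2}$. Uniformly over good samples, $w\in\mathcal W$ and $\theta\in[0,T]$,
$$\|\pi_wP_{s+1+\theta}-\pi\|_\TV=2\Phi\left(\frac{S(w)e^{-\gamma\theta}}2\right)-1+o(1).$$
\end{prop}
\begin{proof}
Put $u=s+1+\theta$, $a_k=P_u\sigma_k$ and $V=\sum_kw_k^2a_k^2$. By reversibility, the density of $\pi_{\xi w}P_u$ with respect to $\pi$ is
$$f_\xi(x)=\frac{P_u(e^{\xi w\cdot\sigma})(x)}{\pi(e^{\xi w\cdot\sigma})}=\frac{Z_{\delta_xP_u}}{Z_\pi}\,e^{\xi w\cdot a(x)-V(x)/2}.$$
Let $x\sim\pi$ be independent of the uniform signs $\xi$. By Lemma \ref{signs}, the ratio of the two $Z$'s tends to 1 in probability. The function $\lambda\mapsto(1-e^\lambda)_+$ is bounded, monotone and Lipschitz. So the second part of Proposition \ref{symm} gives
$$\|\pi_wP_u-\pi\|_\TV=\E(1-f_\xi(x))_++o(1)=\E\left(1-e^{\xi w\cdot a(x)-V(x)/2}\right)_++o(1).$$

Condition on $x$ and replace $\xi w\cdot a(x)$ by a $N(0,V(x))$ variable. If $V\ge|w|_\infty$, the Berry-Esseen theorem bounds the error by $C|w|_\infty/\sqrt V\le C|w|_\infty^{1/2}$. Otherwise, both expectations are at most $C|w|_\infty^{1/2}$. The Gaussian expectation equals $2\Phi(\sqrt V/2)-1$, which is a uniformly continuous function of $V\ge0$.

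It remains to show that $V$ concentrates. We have
$$\partial_jV=2\sum_kw_k^2a_k\,\partial_ja_k-2\sigma_j\sum_kw_k^2(\partial_ja_k)^2.$$
By (\ref{contract}), the matrix $(\partial_ja_k)$ has operator norm at most 1. The same then holds for $((\partial_ja_k)^2)$, whose row and column sums are at most 1. Hence $\Lip(V)^2\le16\sum_kw_k^4$, and $\Var_\pi(V)\to0$ by Proposition \ref{poincare}. Finally, by Lemma \ref{rate},
$$\pi(V)=\sum_kw_k^2q_k(2u)=(1+o(1))S(w)^2e^{-2\gamma\theta}.\qedhere$$
\end{proof}

\section{Proof of Theorems \ref{thm-window} and \ref{thm-profile}}

The last ingredient compares the chain started at a point with the chain started from a tilted measure. We insert into the evolution a period with an external field. As this period is made longer, we adjust the field so that the final magnetization does not move. By Lemma \ref{split}, the final law then hardly moves either.

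\begin{prop}\label{replace}
Fix $A>0$. Consider a good sample, a point $x\in\Omega$ and a time $t\in[0.46\log n,1.5\log n]$ with $|y(t)|\le A$. For large $n$, there is $w\in\mathcal W$ such that
$$\|\delta_xP_t-\pi_wP_{s+1}\|_\TV=o(1),$$
uniformly in the sample, $x$ and $t$.
\end{prop}
\begin{proof}
Let $t_1=t-s-2$ and $Y=|y(t_1)|$. By (\ref{slave}), $Y\le CAe^{(1+Cb)s}$. For $1\le r\le2\log n$ and $w\in\mathcal W$, define
$$\eta=\mu_{t_1}P_r^w,\qquad\nu=\eta P_s,\qquad a(r,w)=\nu(\sigma).$$
At $(r,w)=(1,0)$ we have $\nu P_1=\delta_xP_t$.

\medskip\noindent\textbf{The two derivatives:} Fix a function $G$. We have
$$\partial_r\eta(G)=\mu_{t_1}(LP_r^wG)+\mu_{t_1}\big((m^w-m)\cdot\nabla P_r^wG\big),$$
so (\ref{slave}) and (\ref{contract}) give
\begin{equation}\label{dr}
|\partial_r\eta(G)|\le(2Y+|w|)e^{-\rho r}\|\nabla G\|_\eta.
\end{equation}
With $\eta_u=\mu_{t_1}P_u^w$, formula (\ref{perturb}) gives
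$$\frac{\partial}{\partial w_k}\eta(G)=\int_0^r\eta_u\big((1-(m_k^w)^2)\,\partial_kP^w_{r-u}G\big)\,\dd u.$$
Under $\eta_u$, the function $m_k^w$ has mean $o(1)$ by Proposition \ref{symm}, and variance at most $Cb^2$. Hence $\eta_u((m_k^w)^4)\le Cb^2$. We bound the term containing $(m_k^w)^2$ by Cauchy-Schwarz and (\ref{contract}), and the other by (\ref{response}), to get
\begin{equation}\label{dw}
\left|\nabla_w\eta(G)-(1-e^{-r})\,\eta(\nabla G)\right|\le Cb\|\nabla G\|_\eta.
\end{equation}

\medskip\noindent\textbf{Choice of the field:} Let $B$ be the Jacobian matrix of $a$ with respect to $w$. For $G_z=P_s(z\cdot\sigma)$ we have $B^\top z=\nabla_w\eta(G_z)$. By (\ref{dw}) and the second part of Lemma \ref{split},
\begin{equation}\label{invert}
|B^\top z|\ge\tfrac13\|\nabla G_z\|_\eta\ge\tfrac13e^{-(1+\delta)s}|z|\ge n^{-0.02}|z|.
\end{equation}
So $B$ is invertible, and we can solve
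$$w'(r)=-B^{-1}\partial_ra,\qquad w(1)=0,$$
until $r=2\log n$ or $w$ reaches the boundary of $\mathcal W$. Along the solution, $a(r,w(r))=a(1,0)$. For every $z$, (\ref{dr}) and (\ref{invert}) give
$$|w'\cdot B^\top z|=|\partial_r\eta(G_z)|\le3(2Y+|w|)e^{-\rho r}|B^\top z|.$$
By Gr\"onwall's inequality,
\begin{equation}\label{wsize}
|w(r)|\le CY<n^{0.02}\qquad\text{and}\qquad|w'(r)|\le CYe^{-\rho r}.
\end{equation}

Suppose that $|w_k(r)|=n^{-0.03}$ for some $k$ and $r$. We apply the first part of Proposition \ref{symm} at $(r,w)$ and at $(1,0)$. Since $a(r,w)=a(1,0)$, we get
$$|a(r,T_kw)-a(r,w)|\le|a(r,T_kw)-T_ka(r,w)|+|T_ka(1,0)-a(1,0)|\le2n^{-1/9}.$$
On the other hand, the first two derivatives of the generator with respect to $w_k$ have the form $\chi\,\partial_k$ with $|\chi|\le1$. Differentiating Duhamel's formula twice and using (\ref{contract}), we find $|\partial_{w_k}^2P_r^wG|\le(r+r^2)\Lip(G)$. Thus $|\partial_{w_k}^2a|\le C\log^2n$, and Taylor's formula with (\ref{invert}) yields
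$$|a(r,T_kw)-a(r,w)|\ge2n^{-0.05}-Cn^{-0.06}\log^2n.$$
These bounds are incompatible for large $n$. Hence the solution stays in $\mathcal W$ up to $r=2\log n$.

\medskip\noindent\textbf{Weak approximation:} Fix $g$ and $r$. Choose $z$ and $G=P_s(g-z\cdot\sigma)$ as in the third part of Lemma \ref{split}, for the measure $\eta$. The mean of $z\cdot\sigma$ under $\nu$ is constant along the solution. So the derivative of $\nu(g)$ along the solution, at this value of $r$, equals $\partial_r\eta(G)+w'\cdot\nabla_w\eta(G)$. By (\ref{dr}), (\ref{dw}) and (\ref{wsize}),
\begin{equation}\label{weak}
\left|\frac{\dd}{\dd r}\nu(g)\right|\le CYe^{-\rho r}e^{-(1+\delta)s}\|\nabla g\|_\nu\le CAe^{-\rho r}n^{Cb-\delta/100}\|\nabla g\|_\nu.
\end{equation}

\medskip\noindent\textbf{Passage to total variation:} Let $u\in[0,1]$. Under $\nu P_u$, the function $m_k=\tanh(\partial_kH)$ has mean $o(1)$ and $\partial_kH$ has variance at most $Cb^2$. So the mean of $\partial_kH$ lies in $[-1,1]$. Apply Lemma \ref{expmom} to $\pm c_0\partial_kH/b$ and take a union bound over $k$. With $\nu P_u$-probability at least $1-1/n$, we have $\max_k|\partial_kH|\le Cb\log n$, and therefore $\min_kc_k\ge n^{-Cb}$.

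Now let $|g|\le1$. Since $|\nabla P_{1-u}g|^2\le n$, (\ref{contract}) and (\ref{var-id}) give
$$\|\nabla P_1g\|_\nu^2\le\int_0^1\|\nabla P_{1-u}g\|^2_{\nu P_u}\,\dd u\le1+n^{Cb}\int_0^1\nu P_u(\Gamma(P_{1-u}g))\,\dd u\le1+n^{Cb}.$$
We apply (\ref{weak}) to $P_1g$ and integrate over $r$. For $r=2\log n$ and $w=w(r)$,
$$\|\delta_xP_t-\mu_{t_1}P_r^wP_{s+1}\|_\TV\le CAn^{Cb-\delta/100}.$$
This tends to 0 if $b_0$ is small enough. Finally, $\|\mu_{t_1}P_r^w-\pi_w\|_\TV\le n^{1-2\rho}\to0$ by (\ref{crude}).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-window}}]
The bound on the window follows from Lemma \ref{reduction} and Proposition \ref{poincare}. Since $\tmix=\max_xt_x$, the same bound holds for $\tmix$. The upper bound on $\tmix(\varepsilon)$ is (\ref{crude}).

For the lower bound, note that $y(0)=m(x)-x$. Proposition \ref{velocity} gives
\begin{equation}\label{lower}
|m(x)-x|\le C\varepsilon^{-1/2}e^{(1+Cb)t_x(1-\varepsilon)}.
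\end{equation}
As $m_i$ does not depend on $x_i$, the uniform average of $|m(x)-x|^2$ over $\Omega$ is at least $n$. So the left side is at least $\sqrt n$ for some $x$.

The last assertion follows from Lemma \ref{pspin}, because an external field does not change the Hessian.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-profile}}]
Samples are good with probability tending to 1. It is therefore enough to work along an arbitrary sequence of good samples.

\medskip\noindent\textbf{A given starting point:} Let $x=x_n$ be any sequence of configurations and $\tau=t_x(\varepsilon_0)$. Since $\nabla H$ is odd, (\ref{osc}) gives $|m(x)|\le|\nabla H(x)|\le b\sqrt n$. By (\ref{lower}) and (\ref{crude}), we have $0.47\log n\le\tau\le1.1\log n$ for large $n$. In particular, $\dd_x(\tau)=\varepsilon_0$ by continuity.

Fix $\theta$ and let $T=2|\theta|+1$. By Proposition \ref{velocity}, $|y(\tau-T)|\le Ce^{2T}$. Let $w$ be the field given by Proposition \ref{replace} at time $\tau-T$. The semigroup contracts total variation, so Proposition \ref{gauss} gives, uniformly in $u\in[0,2T]$,
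$$\dd_x(\tau-T+u)=2\Phi\left(\frac{S(w)e^{-\gamma u}}2\right)-1+o(1).$$
Taking $u=T$ shows that $S(w)e^{-\gamma T}\to1$. Taking $u=T+\theta/\gamma$ then gives $\dd_x(\tau+\theta/\gamma)\to\Psi(\theta)$. As the sequence $x_n$ was arbitrary, the convergence is uniform in the starting point.

\medskip\noindent\textbf{The worst starting point:} Let $x_*$ maximize $t_x(\varepsilon_0)$. Each $\dd_x$ is non-increasing, so
$$\dd_{x_*}\left(t_{x_*}(\varepsilon_0)+\frac\theta\gamma\right)\le\dd_n\left(\tmix(\varepsilon_0)+\frac\theta\gamma\right)\le\max_x\dd_x\left(t_x(\varepsilon_0)+\frac\theta\gamma\right).$$
Both bounds converge to $\Psi(\theta)$, which completes the proof.
\end{proof}

\end{document}
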